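\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\e{\epsilon}
\newcommand\ft{\mathfrak t}
\newcommand\fa{\mathfrak a}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\renewcommand\theassumption{A\arabic{assumption}}

\begin{document}

\title[Embedded eigenvalues and tubes]{Absence of embedded eigenvalues for potentials which are small on tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koch and Tataru proved that $-\Delta-W$ has no positive eigenvalues if the $L^{\frac{n+1}2}$ norm of $W$ on the annulus $|x|\approx R$ tends to zero. We show that, up to an arbitrarily small power of this norm, only the norm of $W$ on tubes of length $R$ and width $R^{1/2}$ around classical trajectories matters. The result contains their main theorem and allows the same $C^2$ long range potentials. The small power cannot be omitted: in every dimension $n\ge2$ we construct a real potential whose norms on tubes tend to zero and which has a positive eigenvalue.
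\end{abstract}

\maketitle

\section{Introduction}

Consider the operator $-\Delta-W$ in $\R^n$, $n\ge 2$. If $W$ decays at infinity, one expects no eigenvalues in $(0,\infty)$. The question is how the decay should be measured. Throughout we set
\[
d=n-1,\qquad q=\frac{n+1}2,\qquad p=\frac{2(n+1)}{n-1},\qquad A_R=\{R\le|x|\le 2R\}.
\]

Two answers are known. Kato \cite{K} excluded positive eigenvalues when $W=o(1/|x|)$, and Agmon \cite{A} and Simon \cite{S} added long range potentials. The Wigner--von Neumann potential \cite{WN}, of size $1/|x|$, shows that this rate is optimal. Ionescu and Jerison \cite{IJ} treated $W\in L^{n/2}$, and Koch and Tataru \cite{KT} reached $W\in L^q$. This exponent is optimal too, because a potential bounded by $C(1+|x_1|+|x'|^2)^{-1}$ can have a positive eigenvalue \cite{IJ,FS}. The main theorem of \cite{KT}, to our knowledge still the best general result of this type, allows the sum of a potential of each kind.

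The two examples have very different $L^q$ norms on $A_R$. However, a tube of length $R$ and width $R^{1/2}$ has volume $R^q$, and for both examples the largest $L^q$ norm on such a tube is of order one. This suggests that the norm on tubes is what matters. We prove that this is true up to an arbitrarily small power of the norm on the annulus, and false without it.

As in \cite{KT} the eigenvalue is made part of a long range potential $V$, and the equation is
\begin{equation}\label{eq}
(-\Delta-V)u=Wu .
\end{equation}
The hypothesis on $V$ is the one in \cite{KT}.

\begin{assumption}[The long range potential]
The function $V$ is real and $C^2$, $|\nabla^jV|\lesssim\la x\ra^{-j}$ for $j=0,1,2$, and
\[
\liminf_{|x|\to\infty}V>0,\qquad \tau_0:=-\liminf_{|x|\to\infty}\frac{x\cdot\nabla V}{4V}<\frac12 .
\]
\end{assumption}

\begin{definition}
A ray of $V$ is the projection of a null bicharacteristic of $|\xi|^2-V$, that is, a unit speed curve with
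\begin{equation}\label{ray}
\ddot\gamma=\frac{\nabla V-(\dot\gamma\cdot\nabla V)\dot\gamma}{2V}.
\end{equation}
For large $R$, an $R$-tube is the $R^{1/2}$-neighborhood of an arc of a ray which lies in $A_R$ and has length at most $R$.
\end{definition}

Local singularities are measured in the multiplier space of \cite{KT}. Let $\sigma=\frac1{n+1}$ if $n\ge3$, and fix $0<\sigma<\frac13$ if $n=2$. Fix $0\le\varphi\in C_0^\infty(B(0,1))$ with integral one.

\begin{definition}
$X$ is the space of multipliers from $W^{\sigma,p}$ to $W^{-\sigma,p'}$. For $W\in X_{loc}$ we set $W^*(x)=\|\varphi(\cdot-x)W\|_X$ and
\[
\fa_R(W)=\|W^*\|_{L^q(A_R)},\qquad \ft_R(W)=\sup_{R\text{-tubes }T}\|W^*\|_{L^q(T\cap A_R)} .
\]
\end{definition}

We have $W^*(x)\lesssim\|W\|_{L^q(B(x,1))}$, and for $n\ge3$ also $W^*(x)\lesssim\|W\|_{L^{n/2}(B(x,1))}$. So the reader may think of $W^*$ as $|W|$. Covering $A_R$ with balls of radius $R^{1/2}$ we see that
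\begin{equation}\label{ta}
\ft_R\le\fa_R\lesssim R\,\ft_R .
\end{equation}

\begin{assumption}[The short range potential]
$W=W_1+W_2$ with $W_1\in X_{loc}$ and $W_2\in L^\infty$, both possibly complex, and
\[
\limsup_{R\to\infty}\ \ft_R(W_1)^{1-\e}\,\fa_R(W_1)^{\e}<\delta,\qquad \limsup_{|x|\to\infty}|x||W_2(x)|<\delta .
\]
\end{assumption}

\begin{theorem}\label{main}
Let $V$ satisfy A1, let $\tau_1>\tau_0$ and $0<\e\le1$. Then there is $\delta>0$ with the following property. If $W$ satisfies A2, and $u\in H^1_{loc}(\R^n)$ solves \eqref{eq} with $\la x\ra^{\tau_1-\frac12}u\in L^2$, then $u=0$.
\end{theorem}

The case $\e=1$ gives \cite[Theorem 3]{KT}, since $\|W^*\|_{L^q}\lesssim\|W\|_X$ (see the appendix).\footnote{Our growth condition on $u$ is the one used in the proof in \cite{KT}. The statement there has $1+|x|^2$ in place of $\la x\ra$. This is a misprint, as the regular radial solution of $\Delta u+u=0$ shows.} At the other end, \eqref{ta} yields a condition on tubes alone.

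\begin{corollary}\label{cor}
Let $V$ satisfy A1 and let $\ft_R(W)=O(R^{-c})$ for some $c>0$. Then \eqref{eq} has no nonzero solution in $H^1_{loc}\cap L^2$. In particular $-\Delta-W$ has no positive eigenvalues if this bound holds for straight tubes.
\end{corollary}

For example, suppose that $|W|\lesssim\la x\ra^{-\gamma}$, and that in each $A_R$ the support of $W$ is covered by unit balls whose centers are $\gtrsim R^{1/2}$ apart. The corollary applies for $\gamma>\frac1{n+1}$, while \cite{KT} in general requires $\gamma\ge\frac n{n+1}$. If each tube meets a bounded number of the balls, then every $\gamma>0$ is allowed.

One would like to take $\e=0$, which would merge the conditions of Kato and of Koch and Tataru into one. This is impossible.

\begin{theorem}\label{counter}
Let $n\ge2$ and $V=1$. There is a real bounded potential $W$, with $W(x)\to0$ as $|x|\to\infty$ and $\ft_R(W)\to0$ as $R\to\infty$, such that \eqref{eq} has a nonzero solution in $H^2(\R^n)$.
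\end{theorem}

Thus Theorem \ref{main} holds exactly for $\e>0$. We do not determine the slowest growing function of $\fa_R/\ft_R$ which could replace its $\e$-th power. The other parameters are sharp as well. The example of \cite{IJ} prevents raising $q$. The Wigner--von Neumann example shows that Corollary \ref{cor} fails if the tubes are made thinner or shorter by a power of $R$. The decay of $\nabla^2V$ cannot be relaxed by a power either; see Section \ref{examples}.

The main new estimate is Theorem \ref{disp}. Its model is the inequality of Carbery, Iliopoulou and Wang \cite{CIW}, which bounds the Fourier extension operator in $L^2(B_R,w\,dx)$ in terms of $R^\e\sup_T\|w\|_{L^q(T)}$. It rests on the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}. (The related Mizohata--Takeuchi inequality, with line integrals of $w$, is false \cite{C,CGK}.) We need two things beyond \cite{CIW}. The coefficients must be allowed to vary with only two derivatives. Also, the factor $R^\e$ must be removed, since otherwise even $W\in L^q$ would be lost.

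In Section \ref{carl} we state a Carleman estimate and deduce Theorem \ref{main}. Its proof follows the plan of \cite{KT}, in which a global $L^2$ bound is combined with local dispersive bounds. The $L^2$ bound is in Section \ref{l2sec}, the dispersive bounds are in Sections \ref{dispsec} and \ref{locsec}, and they are put together in Section \ref{glue}. Section \ref{examples} contains the counterexamples.

Unmarked norms are $L^2$ norms. We fix $m=3n$, and $A$ denotes an exponent which may be taken arbitrarily large.

\section{Carleman estimates and the absence of eigenvalues}\label{carl}

Since $V$ is bounded, $\tau_0\ge0$. We may decrease $\tau_1$ so that $\tau_1<\frac12$. Fix $\mu$ and $\alpha$ with
\[
1-2\tau_1<\mu<1-2\tau_0,\qquad \mu<\alpha<1 .
\]
For $\tau\ge1$ and $\nu>0$ define the following functions of $r=|x|$:
\[
\beta=\frac{\tau r^\alpha}{1+\nu r^{2\alpha}},\quad h=\int_1^r\Big(\tau_1-\frac12+\beta\Big)\frac{dr}r,\quad \Lambda=1+\frac\beta r,\quad \ell=\frac r{\sqrt{1+\beta}} .
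\]
The parameter $\nu$ flattens the weight $e^h$ at infinity, as in \cite{KT}. Set
\[
\mathcal N(u)=\|e^h\Lambda u\|+\|e^h\nabla u\| .
\]

\begin{proposition}\label{carleman}
Assume A1 and A2, with $\delta$ small depending on $n$, $\sigma$, $V$, $\tau_1$, $\e$. Then there is $R_0$ such that
\begin{equation}\label{ce}
\mathcal N(u)\lesssim\|e^h\ell\,(\Delta+V+W)u\|
\end{equation}
for all $u\in H^1$ with compact support in $\{r>R_0\}$, uniformly in $\tau\ge1$ and $0<\nu\le\nu(\tau)$.
\end{proposition}

We first record how $W_1^*$ is used. Let $\tilde\varphi\in C_0^\infty(B(0,2))$ equal one on $B(0,1)$, and let $n_v(y)=\|\tilde\varphi(\cdot-y)v\|_{W^{\sigma,p}}$. From $W_1=\int\varphi(\cdot-y)W_1\,dy$ we get
\begin{equation}\label{form}
|\la W_1v,v'\ra|\le\int_{\dist(y,\supp v)\le1}W_1^*\,n_v\,n_{v'}\,dy
\end{equation}
and $W_1^*(x)\lesssim\int_{B(x,2)}W_1^*$. Together with \eqref{ta} and $H^1\subset W^{\sigma,p}$ this gives
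\begin{equation}\label{sup}
W_1^*(x)\lesssim\delta\ \text{ for large }|x|,\qquad \|n_v\|\lesssim\|v\|_{H^1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1: decay.} By \eqref{form} and \eqref{sup}, Caccioppoli's inequality holds uniformly on unit balls far from the origin. Hence $\la x\ra^{\tau_1-\frac12}\nabla u\in L^2$. Let $\chi$ be smooth, zero for $r\le2$ and one for $r\ge3$. We apply \eqref{ce} to $\chi(x/R_0)(1-\chi(x/R))u$. For fixed $\tau$ and $\nu$ we have $e^h\ell\le C_{\tau,\nu}r^{\tau_1+\frac12}$, so the commutator with the outer cutoff tends to zero as $R\to\infty$. Then we let $\nu\to0$ and obtain
\[
\|r^{\tau_1-\frac12}e^{\tau r^\alpha/\alpha}u\|_{L^2(r>3R_0)}\le C e^{\tau(3R_0)^\alpha/\alpha},
\]
with $C$ independent of $\tau$.

{\bf Step 2: compact support.} Letting $\tau\to\infty$ we find that $u=0$ for $r>3R_0$.

{\bf Step 3: unique continuation.} Now $(-\Delta-1)u=\tilde Wu$, where $\tilde W\in X$ is a compactly supported cutoff of $V+W-1$. For such potentials there are no nonzero compactly supported $H^1$ solutions. This is a special case of \cite[Theorem 3]{KT}; for $\tilde W\in L^{n/2}$, $n\ge 3$, it goes back to \cite{JK}.
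\end{proof}

\section{The $L^2$ Carleman estimate}\label{l2sec}

The next result is a variant of \cite[Section 3]{KT}. We include the proof because our weights are different.

\begin{proposition}\label{l2}
Proposition \ref{carleman} holds for $W=0$.
\end{proposition}

\begin{proof}
We may assume $u\in H^2$. Let $t=\ln r$, let primes denote $t$ derivatives, and set $b=h'=\tau_1-\frac12+\beta$. On $\R\times\mathbb S^{n-1}$ the functions $v=e^hr^{\frac{n-2}2}u$ and $f=e^hr^{\frac{n+2}2}(\Delta+V)u$ satisfy
\[
v''-2bv'+(b^2-b'+r^2V)v-Lv=f,\qquad L=-\Delta_{\mathbb S^{n-1}}+\tfrac{(n-2)^2}4 .
\]
Integration by parts gives
\begin{equation}\label{mult}
-2\Re\la f,v'+\mu v\ra=\int(4b+2\mu)|v'|^2+2\mu|L^{1/2}v|^2+Q|v|^2,
\end{equation}
where
\[
Q=r^2\big((2-2\mu)V+V'\big)+2b(b'-\mu b)-b'' .
\]
By the choice of $\mu$ we have $4b+2\mu\gtrsim1+\beta$, and the first term of $Q$ is $\gtrsim r^2$ for large $r$. The rest of $Q$ equals $2\beta(\beta'-\mu\beta)+O(1+\beta)$, and
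\[
\beta'=\alpha\beta\,\frac{1-\nu r^{2\alpha}}{1+\nu r^{2\alpha}} .
\]
If $\nu r^{2\alpha}$ is below a small constant, then $\beta'-\mu\beta\gtrsim\beta$. Otherwise $\beta\le\tau r^\alpha\ll r$, provided $\nu\le\nu(\tau)$. In both cases $Q\gtrsim r^2+\beta^2$ for $r\ge R_0$, with $R_0$ independent of $\tau$. By \eqref{mult} and the Cauchy--Schwarz inequality,
\[
\int|v'|^2+|L^{1/2}v|^2+(r^2+\beta^2)|v|^2\lesssim\int\frac{|f|^2}{1+\beta}.
\]
In the original variables this gives \eqref{ce}.
\end{proof}

\section{A dispersive estimate with tube weights}\label{dispsec}

In this section the variables are $(t,x)\in\R\times\R^d$. Let $R$ be large and let $a(t,x,\xi)$ be a smooth real symbol such that
\begin{equation}\label{symb}
\begin{gathered}
|a_\xi(t,x,0)|\lesssim1,\qquad a_{\xi\xi}\gtrsim \mathrm{Id},\\
|\partial_{t,x}^\gamma\partial_\xi^{\gamma'}a|\lesssim R^{-\min(|\gamma|,\,1+|\gamma|/2)}\quad\text{if }|\gamma|\ge1\text{ or }|\gamma'|\ge2 .
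\end{gathered}
\end{equation}
These are the bounds for $C^2$ coefficients mollified on the scale $R^{1/2}$. Let $S(t,t')$ be the unitary propagator of $D_t+a^w(t,x,D)$. Fix $0<\theta\le1$ and a real $\chi\in C_0^\infty(\{|\xi|<\theta\})$. Let $I$ be an interval with $1\le|I|\le c_0R$, where $c_0$ is small depending on $\theta$ and \eqref{symb}. For a weight $w\ge0$ on $I\times\R^d$ we set
\[
\ft^I(w)=\sup\big\|\la R^{-1/2}(x-x^t)\ra^{-m}w\big\|_{L^q(I\times\R^d)} .
\]
The supremum is over the solutions $(x^t,\xi^t)$ of $\dot x=a_\xi$, $\dot\xi=-a_x$ with $|\xi^t|\le4\theta$ on $I$.

\begin{theorem}\label{disp}
For $0<\e\le1$ and $t_0\in I$ we have, uniformly in $R$,
\[
\int_{I\times\R^d}w\,|\chi(D)S(t,t_0)f|^2\lesssim\ft^I(w)^{1-\e}\|w\|_{L^q}^\e\|f\|^2 .
\]
\end{theorem}

We first prove a bound which loses a small power of the phase space diameter of the data. Then we show that only diameters up to a power of $\|w\|_{L^q}/\ft^I(w)$ have to be considered.

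\subsection*{Rescaling and wave packets}
An interval $J\subset I$ of length $N^2\ge1$ is mapped to $[0,1]$ by a translation and the substitution $(t,x,\xi)\to(N^2t,Nx,\xi/N)$. We multiply $a$ and $w$ by $N^2$, and solutions by $N^{d/2}$. This preserves $\|w\|_{L^q}$, $\|u(t)\|$ and $\int w|u|^2$. With $z=(x,\xi)$, the new symbol satisfies $a_{\xi\xi}\gtrsim\mathrm{Id}$ and
\begin{equation}\label{norm}
\begin{gathered}
|\partial_z^\gamma a|\lesssim1\ \ (|\gamma|\ge2),\qquad |\partial_z^2a_\xi|\lesssim N^{-1},\qquad|\partial_t\partial_za_\xi|\lesssim1,\\
|a_\xi|\lesssim N+|\xi|,\qquad |a_x|\lesssim c_0N,\qquad|\partial_za_x|\lesssim c_0 .
\end{gathered}
\end{equation}
The Hamilton flow $z\mapsto z^t=(x^t,\xi^t)$ from time $0$ preserves measure and is bi-Lipschitz for $|t|\le2$. For two trajectories $z^t,\tilde z^t$ and $t,t'\in[0,1]$, \eqref{norm} gives
\[
(x^t-\tilde x^t)-(x^{t'}-\tilde x^{t'})=(t-t')\big(H(\xi^{t'}-\tilde\xi^{t'})+O(c_0|z-\tilde z|)\big),
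\]
where $H$ is an average of values of $a_{\xi\xi}$. Therefore
\begin{equation}\label{trans}
|x^t-\tilde x^t|+|x^{t'}-\tilde x^{t'}|\gtrsim|t-t'|\,|z-\tilde z| .
\end{equation}

Conjugation by the phase space translation along a trajectory $z_0^t$, and by a scalar phase, replaces $a$ by
\begin{equation}\label{gal}
a(t,z_0^t+z)-a(t,z_0^t)-\partial_za(t,z_0^t)\cdot z .
\end{equation}
It replaces $|u(t,x)|$ by $|u(t,x+x_0^t)|$ and $z^t$ by $z^t-z_0^t$.

A \emph{packet of size $\lambda$ at $(y,\eta)$} is a function $\lambda e^{i\eta\cdot x}g(x-y)$, where $g$ stays in a bounded subset of the Schwartz space. Let $g_z$ be the standard Gaussian packet at $z$. Then $f=\int F(z)g_z\,dz$ with $F(z)=c\la f,g_z\ra$ and $\|F\|\approx\|f\|$. We use three standard facts.
\begin{enumerate}
\item[(P1)] If $|\partial^\gamma \varrho(z')|\le C_\gamma\lambda\la z'-z\ra^C$ for all $\gamma$, then $\varrho^w$ maps packets of size one at $z$ to packets of size $\lambda$ at $z$.
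\item[(P2)] If $G_z$ is a packet of size $\lambda(z)$ at $z^t$, then $\|\int FG_z\,dz\|\lesssim\|\lambda F\|$.
\item[(P3)] For $|t|\le2$, $S(t,0)g_z$ is a packet of size one at $z^t$.
\end{enumerate}
The first is the continuity of Weyl operators on the Schwartz space, and the second is Schur's test. For the third see \cite[Proposition 4.3]{KT1}. Indeed, the commutator of \eqref{gal} with a monomial of degree $j$ in $(x,D)$ has a symbol which is $O(\la z\ra^j)$ with all its derivatives, so energy estimates propagate all Schwartz seminorms.

By (P3) the kernel of $S(1,0)$ is bounded by $C\int\la x-x^1\ra^{-A}\la x'-x^0\ra^{-A}dz$, which is $O(1)$ by \eqref{trans}. Scaling back, and using Bernstein's inequality if $|t-t'|\le1$, we find that $\chi(D)S(t,t')\chi(D)$ maps $L^1$ to $L^\infty$ with norm $O(|t-t'|^{-d/2})$. By interpolation, in the original variables,
\begin{equation}\label{decay}
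\|\chi(D)S(t,t')\chi(D)\|_{L^{p'}\to L^p}\lesssim|t-t'|^{-1/q'},\qquad t,t'\in I .
\end{equation}

\subsection*{An estimate with loss}
We work in the rescaled variables. For $F\in L^2(\R^{2d})$ and a dyadic cube $Q\subset\R^{2d}$ let
\[
u_Q(t)=\int_QF(z)S(t,0)g_z\,dz,\qquad \ft^Q(w)=\sup_{z\in Q}\|\la x-x^t\ra^{-m}w\|_{L^q}.
\]

\begin{lemma}\label{loss}
Let $Q\subset\{|\xi|\le4N\}$ have side $K$, with $1\le K\le N$. Let $w\ge0$ be supported in $|t|\le1+K^{-1}$. Then for each $\e'>0$
\[
\int w|u_Q|^2\lesssim K^{\e'}\,\ft^Q(w)\,\|F\|_{L^2(Q)}^2 .
\]
\end{lemma}

We use the decoupling theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD} for the paraboloid, in the following affine form. Let $P$ be a quadratic polynomial on $\R^d$ whose Hessian is comparable to the identity. Let $B_j\subset B(0,C)$ be balls of radius $C/M$ with bounded overlap. If $E_j$ has space-time spectrum in $\{\xi\in B_j,\ |\xi_0+P(\xi)|\le CM^{-2}\}$, then
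\begin{equation}\label{bd}
\Big\|\sum E_j\Big\|_{L^p(\R^{1+d})}^2\le C_{\e'}M^{\e'}\sum\|E_j\|_{L^p(\R^{1+d})}^2 .
\end{equation}
The induction below is a weighted form of the one in \cite{GIOW}; compare \cite{CLPY}. Decoupling for smooth variable coefficients by freezing them on small scales is due to \cite{BHS}, and a refined version is in \cite{ILX}. With our regularity the errors from freezing do not decay rapidly, and they must be summed along tubes.

\begin{proof}
Let $\mathcal B(K)$ be the best constant in place of $K^{\e'}$, over all admissible $Q$, $F$, $w$. By (P3) and H\"older's inequality $\mathcal B(K)\lesssim K^C$. Let $M$ be a large power of two. Splitting $Q$ gives $\mathcal B(K)\le M^{4d}\mathcal B(K/M^2)$ for $K\ge M^2$. Hence it suffices to prove
\begin{equation}\label{rec}
\mathcal B(K)\le C_{\e'}M^{\e'}\mathcal B(K/M)+C_M,\qquad M^2\le K\le N/M^2 .
\end{equation}
Indeed, for $M$ large this gives $\mathcal B(K)\lesssim K^{2\e'}$. Implicit constants below do not depend on $M$.

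{\bf (i) Cells.} We apply \eqref{gal} with $z_0$ the center of $Q$. Since $|\dot z_0^t|\lesssim N$, the new symbol, still called $a$, satisfies
\begin{equation}\label{cent}
|\partial_za|+|\partial_ta_\xi|\lesssim|z| .
\end{equation}
The bounds for its higher $z$ derivatives are unchanged. Also $|z^t|+|\dot z^t|\lesssim K$ for $z\in Q$.

Let $\vartheta=M^2K^{-2}\le K^{-1}$. We cover $\supp w$ by a grid of cells $c$, each the product of an interval $[t_c,t_c+\vartheta]$ and a unit cube with center $x_c$. Let $\psi_c(x)$ be a smooth cutoff which equals one on this cube and is supported in its double. Put
\[
I_c=\{|t-t_c|\le K^{-1}\},\quad \rho_c(z)=\la x^{t_c}-x_c\ra,\quad \mu_c^2=\int_Q|F|^2\rho_c^{-2m}dz .
\]
For $t\in I_c$ and $z\in Q$ we have $|z^t-z^{t_c}|\lesssim1$. So $\psi_cS(t,0)g_z$ is a packet of size $\rho_c^{-A}$ at $z^t$. We measure errors in the norm $\|f\|_K=\|\la D/K\ra^df\|$. Property (P2) holds in this norm for $z\in Q$, and $\|f\|_{L^p}\lesssim K^{2/p}\|f\|_K$.

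Divide $Q$ into cubes $\square$ of side $K/M$. Call $\square$ near to $c$ if $|x^{t_c}-x_c|\le K/M$ for some $z\in\square$. For the other cubes, (P2) gives
\begin{equation}\label{far}
\|\psi_cu_\square(t)\|_K\lesssim MK^{-1}\mu_c,\qquad t\in I_c .
\end{equation}

{\bf (ii) Freezing the coefficients.} Let $\square$ be near to $c$, so that $|x_c|\lesssim K$. Set
\[
a_c(\xi)=a(t_c,x_c,\xi)-a(t_c,x_c,0),\qquad \varrho=a(t,x,\xi)-a(t,x_c,0)-a_c(\xi).
\]
Then
\[
\big(D_t+a(t,x_c,0)+a_c(D)\big)\psi_cu_\square=[a^w,\psi_c]u_\square-\varrho^w\psi_cu_\square .
\]
Let $t\in I_c$ and $z\in Q$. By \eqref{cent}, the symbols $a$ and $\varrho$ have gradients $O(K)$ at $z^t$. Their higher derivatives are bounded, and
\[
|\varrho(t,z^t)|\lesssim K|x^t-x_c|+K^2|t-t_c|\lesssim K\rho_c(z).
\]
So (P1) applies at $z^t$ to $a-a(t,z^t)$ with $\lambda=K$, and to $\varrho$ with $\lambda=K\rho_c$. Thus the right hand side is a superposition of packets of size $K\rho_c^{-A}$, and its $\|\cdot\|_K$ norm is $O(K\mu_c)$.

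Choose a ball $B_\square$ of radius $CK/M$, and a cutoff $\chi_\square$ adapted to it, such that $\chi_\square=1$ within distance $K/M$ of $\{\xi^{t_c}:z\in\square\}$. Define
\[
E_\square(t)=e^{-i(t-t_c)a_c(D)}\chi_\square(D)\psi_cu_\square(t_c),\qquad\Phi_c(t)=\int_{t_c}^ta(t',x_c,0)\,dt' .
\]
By Duhamel's formula,
\begin{equation}\label{approx}
\|1_{I_c}e^{i\Phi_c}\psi_cu_\square(t)-E_\square(t)\|_K\lesssim(MK^{-1}+K|t-t_c|)\mu_c .
\end{equation}
This also holds for $t\notin I_c$, because $\|E_\square(t)\|_K\lesssim\mu_c$.

{\bf (iii) Decoupling.} Let $b_c(t)=b((t-t_c)/\vartheta)$, where $b$ is a Schwartz function with spectrum in $[-1,1]$ and $|b|\ge1$ on $[0,1]$. The images of the near cubes at time $t_c$ are disjoint, have volume $(K/M)^{2d}$, and lie in $B(x_c,CK/M)\times B_\square$. Hence the balls $B_\square$ have bounded overlap. For $|\xi|\lesssim1$ the function $K^{-2}a_c(K\xi)$ differs from its quadratic Taylor polynomial by $O(K/N)=O(M^{-2})$. So after parabolic scaling \eqref{bd} applies to the functions $b_cE_\square$.

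The errors \eqref{far} and \eqref{approx}, multiplied by $b_c$, have $L^p_{t,x}$ norm at most $C_MK^{-1}\mu_c$. We conclude that
\begin{equation}\label{cell}
\|u_Q\|_{L^p(c)}^2\le C_{\e'}M^{\e'}\sum_\square\|1_{I_c}b_c\psi_cu_\square\|_{L^p}^2+C_MK^{-2}\mu_c^2 .
\end{equation}

{\bf (iv) Summation.} Let $\omega_c=\|w\|_{L^q(c)}$. Since $\frac1q+\frac2p=1$, we have $\int w|u_Q|^2\le\sum\omega_c\|u_Q\|^2_{L^p(c)}$. For $z\in Q$ we have $\omega_c\lesssim\rho_c(z)^m\ft^Q(w)$, and $t_c$ takes $O(K^2)$ values. So the last term of \eqref{cell} contributes at most $C_M\ft^Q(w)\|F\|_{L^2(Q)}^2$.

Now fix $\square$. By duality there are $G_c\ge0$, supported in $I_c\times\supp\psi_c$ and with $\|G_c\|_{L^q}\le1$, such that
\[
\sum_c\omega_c\|1_{I_c}b_c\psi_cu_\square\|_{L^p}^2=\int w_\square|u_\square|^2,\qquad w_\square=\sum_c\omega_c|b_c\psi_c|^2G_c .
\]
As $\sum_c|b_c\psi_c|^{2q'}\lesssim1$, H\"older's inequality gives $w_\square^q\lesssim\sum\omega_c^qG_c^q$. For $z\in Q$ we have $\la x-x^t\ra\approx\rho_c(z)$ both on $c$ and on $\supp G_c$. Hence $\ft^\square(w_\square)\lesssim\ft^Q(w)$. Finally $w_\square$ is supported in $|t|\le1+3/K\le1+M/K$. Applying the definition of $\mathcal B(K/M)$ and summing over $\square$ we obtain \eqref{rec}.
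\end{proof}

For separated cubes the loss turns into a gain.

\begin{lemma}\label{gain}
Let $Q,Q'$ be cubes of side $K$ as in Lemma \ref{loss}, with $\dist(Q,Q')\ge K$. Let $w\ge0$ be supported in $0\le t\le1$, with $\|w\|_{L^q}\lesssim1$ and $\sup_t\|w(t)\|_{L^q}\le B$, where $B\ge1$. Then, with $c_n=\frac1{8q+4}$,
\[
\int w|u_Q||u_{Q'}|\lesssim B^{1/2}K^{-c_n}\|F\|_{L^2(Q)}\|F\|_{L^2(Q')} .
\]
\end{lemma}

\begin{proof}
Let $L=K^{1/(2q+1)}$. As long as there is $z\in Q$ such that what remains of $w$ has $L^q$ norm above $1/L$ on the tube $\{|x-x^t|\le L\}$, we remove that tube. This stops after $O(L^q)$ steps. Write $w=w'+w''$, where $w'$ is the removed part. Then $\ft^Q(w'')\lesssim1/L$.

By \eqref{trans}, a trajectory starting in $Q'$ is within distance $2L$ of the axis of a given removed tube for a time $O(L/K)$. The total time for all removed tubes is $O(L^{q+1}/K)=O(L^{-q})$. Hence $\ft^{Q'}(w')\lesssim B/L+L^{-m}\lesssim B/L$. We apply the Cauchy--Schwarz inequality and Lemma \ref{loss} to $w'$ and to $w''$. This gives the constant $K^{\e'}(B/L)^{1/2}$, and we take $\e'=c_n$.
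\end{proof}

\subsection*{Removing the loss}
The argument below is modeled on proofs of refined Strichartz inequalities such as \cite{BV}, with Lemma \ref{gain} in place of a bilinear restriction theorem.

\begin{proof}[Proof of Theorem \ref{disp}]
Normalize $\|w\|_{L^q}=1$ and put $\eta=\ft^I(w)\le1$. We must show that $\|T\|^2\lesssim\eta^{1-\e}$, where $Tf=w^{1/2}\chi(D)S(t,t_0)f$.

{\bf (i) Localization in time.} For $k\in\Z$ let $E_k$ be the set of $t$ with $2^k<\|w(t)\|_{L^q}\le2^{k+1}$, and let $T_k=1_{E_k}T$. Then $|E_k|\le2^{-kq}$. By \eqref{decay} the operator valued kernel of $T_kT_l^*$ has norm at most
\begin{equation}\label{ker}
C2^{\frac{k+l}2}1_{E_k}(t)\,|t-t'|^{-1/q'}\,1_{E_l}(t').
\end{equation}
By the H\"older and Hardy--Littlewood--Sobolev inequalities,
\[
\|T_kT_l^*\|\lesssim2^{\frac{k+l}2}|E_k|^{s}|E_l|^{s'},\qquad s+s'=\tfrac1q,\quad 0<s,s'<\tfrac12 .
\]
The choice $\{s,s'\}=\{\frac3{8q},\frac5{8q}\}$ gives $\|T_kT_l^*\|\lesssim2^{-|k-l|/8}$. The $T_k$ have orthogonal ranges, so
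\[
\|T\|^2\lesssim\sum_{j\ge0}\min\Big(2^{-j/8},\ \sup_k\|T_k\|^2\Big).
\]
As $\e$ is arbitrary, it suffices to prove $\|T_k\|^2\lesssim\eta^{1-\e}$ uniformly in $k$.

Let $\lambda=2^{-kq}\eta^{-q'}$. We divide $I$ into equal intervals $J$ of length $N^2\ge1$, with $N^2\approx\min(|I|,1+\lambda)$, using a single interval if $|I|\le1+\lambda$. By \eqref{ker}, pairs of nonadjacent intervals contribute at most $C2^k|E_k|\lambda^{-1/q'}\lesssim\eta$ to $\|T_kT_k^*\|$. So it is enough to estimate each $1_JT_k$.

We replace $w$ by $1_{J\cap E_k}w$ and rescale $J$ to $[0,1]$. If $N$ is large, then $N^2\lesssim\lambda$ and the rescaled weight satisfies
\begin{equation}\label{B}
\sup_t\|w(t)\|_{L^q}\lesssim N^{2/q}2^k\lesssim\eta^{-q'/q}\le\eta^{-2}.
\end{equation}
We write the solution as $\int FS(t,0)g_z\,dz$ and assume $\|F\|=1$.

{\bf (ii) Localization in phase space.} The trajectory from $(y,0)$ stays within distance $CN$ of $y$. Thus
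\begin{equation}\label{crude}
\int w\la x-y\ra^{-A}\,dx\,dt\lesssim N^m\eta .
\end{equation}
Let $K_0$ be the largest power of two with $\sqrt d\,K_0\le\theta N$. If $N$ is large, let $\Sigma$ be the union of the dyadic cubes $Q_0$ of side $K_0$ which meet $\{|\xi|\le2\theta N\}$. If $N\lesssim1$, let $\Sigma=\emptyset$. Since $|\xi^t-\xi|\lesssim c_0N$ and $|x^t-x^0|\lesssim N+|\xi|$, (P3) gives
\[
|\chi(D/N)S(t,0)g_z(x)|\lesssim(N+|\xi|)^{-A}\la x-x^0\ra^{-A},\qquad z\notin\Sigma .
\]
By \eqref{crude} these $z$ contribute $O(\eta)$.

In the remaining part we drop $\chi(D/N)$. This replaces $w$ by its convolution with the modulus of the kernel, which preserves all our bounds for $w$. If $(x_{Q_0},\xi_{Q_0})$ is the center of $Q_0$, then
\[
\Big|\sum u_{Q_0}\Big|^2\lesssim\sum\la N^{-1}(x-x_{Q_0})\ra^{d+1}|u_{Q_0}|^2 .
\]
By (P3) and \eqref{crude}, the regions $|x-x_{Q_0}|\ge CN$ contribute $O(\eta)$. It remains to prove
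\[
\int w|u_{Q_0}|^2\lesssim\eta^{1-\e}\|F\|^2_{L^2(Q_0)}
\]
for one cube $Q_0\subset\Sigma$. Its trajectories are among those in the definition of $\ft^I$, so $\ft^{Q_0}(w)\lesssim\eta$.

{\bf (iii) A Whitney decomposition.} Let $K_1$ be the largest power of two not exceeding $\min(K_0,\eta^{-2/c_n})$. Then $|u_{Q_0}|^2$ is a sum of products $u_Q\overline{u_{Q'}}$ of two kinds. Either $Q,Q'$ have side $K_1$ and are adjacent or equal. Or they have the same side $K$, with $K_1\le K<K_0$, and are nonadjacent with adjacent parents. Each cube has $O(1)$ partners.

By Lemma \ref{loss} the first kind gives the constant $K_1^{\e'}\eta\le\eta^{1-2\e'/c_n}$. The second kind occurs only if $K_1\approx\eta^{-2/c_n}$. By Lemma \ref{gain} and \eqref{B} it gives $\eta^{-1}K_1^{-c_n}\lesssim\eta$.
\end{proof}

\section{A local estimate for second order operators}\label{locsec}

We return to $\R^n$. In this section $R$, $\ell$ and $k\in\R^n$ are constants, $R$ is large, and $U$ is a real $C^2$ function. We assume
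\begin{equation}\label{par}
\begin{gathered}
1\le\ell\le R,\qquad|k|\le1,\qquad|k|\ell^2\le R,\\
|U-1|\le c_1,\qquad|\nabla^jU|\lesssim R^{-j}\ \ (j=1,2),
\end{gathered}
\end{equation}
where $c_1=c_1(n)$ is small. We study $P_k=\Delta-2k\cdot\nabla+U$.

For $w\ge0$ let
\[
\ft(w)=\sup_\gamma\|\la R^{-1/2}\dist(\cdot,\gamma)\ra^{-m}w\|_{L^q},\qquad[w]=\ft(w)^{1-\e}\|w\|_{L^q}^\e,
\]
where $\gamma$ runs over the arcs of rays of $U$ of length at most $\ell$. The following norms take the place of $L^p$ and $L^{p'}$:
\[
\|v\|_Y=\sup_{[w]\le1}\|w^{1/2}v\|,\qquad\|f\|_{Y'}=\sup_{\|v\|_Y\le1}\int|fv| .
\]
Since $\ft(w)\le[w]\le\|w\|_{L^q}$, they have these properties.
\begin{enumerate}
\item[(Y1)] $\|v\|_{L^p}\le\|v\|_Y$. If $v$ has spectrum in a fixed ball, then $\|v\|_Y\lesssim\|v\|$, by the H\"older and Sobolev inequalities on unit cubes.
\item[(Y2)] Translation by $y$ has norm $O(\la R^{-1/2}y\ra^m)$ on $Y$ and $Y'$. Hence kernels of size $O(\la x-y\ra^{-A})$ act boundedly on both.
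\item[(Y3)] For disjointly supported functions, $\|\sum v_j\|_Y^2\le\sum\|v_j\|_Y^2$ and, by duality, $\sum\|f_j\|_{Y'}^2\le\|\sum f_j\|^2_{Y'}$.
\end{enumerate}
For $v\in H^1$ let $\|v\|_Z$ be the infimum of $\|v_1\|_Y+\|v_2\|_{H^1}$ over all decompositions $v=v_1+v_2$ in which $v_1\in L^2$ has spectrum in $B(0,10)$. Let $\|\cdot\|_{Z'}$ be the dual norm.

\begin{proposition}\label{local}
Assume \eqref{par}.

A) If $v\in H^1$ and $P_kv=f+g$, then
\[
\|v\|_Z\lesssim\ell^{-1/2}\|v\|+\ell^{1/2}\|g\|_{H^{-1}}+\|f\|_{Z'} .
\]

B) If $\|f\|_{Z'}<\infty$, then there are $\psi$ and $g$ with $P_k\psi=f+g$ and
\[
\ell^{-1/2}\|\psi\|_{H^1}+\ell^{1/2}\|g\|\lesssim\|f\|_{Z'} .
\]
\end{proposition}

\begin{proof}
Part B follows by the Hahn--Banach theorem from part A for $P_k^*=P_{-k}$ with $f=0$. We prove part A.

{\bf (i) The selfadjoint case.} Let $1\lesssim\ell'\le\ell$, let $v\in L^2$ have spectrum in $B(0,10)$, and let $P_0v=f+g$. We claim that
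\begin{equation}\label{sa}
\|v\|_Y\lesssim\ell'^{-1/2}\|v\|+\ell'^{1/2}\|g\|+\|f\|_{Y'} .
\end{equation}
Errors of size $R^{-1}\|v\|$ in $L^2$ can be included in $g$. Mollifying $U$ on the scale $R^{1/2}$ with an even kernel changes $U$ by $O(R^{-1})$ and $\nabla U$ by $O(R^{-3/2})$. By \eqref{ray} the arcs move by $O(R^{1/2})$, so $Y$ changes to an equivalent norm. Hence we may assume that $U$ is mollified. Smooth frequency cutoffs on the unit scale commute with $U$ up to $O(R^{-1})$, so we may also use a finite partition of unity in frequency.

Let $\theta=\theta(n)$ be small and $c_1\ll\theta^2$. A piece with spectrum at distance at least $\theta/4$ from the unit sphere satisfies $\|v\|\lesssim\|P_0v\|$. For it \eqref{sa} follows from (Y1) and its dual. For the other pieces we rotate and write the variables as $(t,x)$, so that the spectrum lies within $\theta/2$ of $(\xi_0,\xi)=(1,0)$. Set
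\[
a=\tfrac12|\xi|^2-1+\chi_1(\xi)\Big(1-\tfrac12|\xi|^2-\sqrt{U-|\xi|^2}\Big),
\]
where $\chi_1$ is a cutoff to $|\xi|\le10\theta$ which equals one for $|\xi|\le5\theta$. Then $a_{\xi\xi}=\mathrm{Id}+O(\theta^2+c_1\theta^{-2})$, and \eqref{symb} holds. For $|\xi|\le5\theta$ we have
\[
\xi_0^2+|\xi|^2-U=(\xi_0-a)(\xi_0+a).
\]
So the curves $(t,x^t)$ in the definition of $\ft^I$ are rays of $U$, and $\ft^I(w)\lesssim\ft(w)$ if $|I|\lesssim\ell$.

We apply to the equation the operator with symbol $-(\xi_0-a)^{-1}$, cut off to the $\theta$-neighborhood of $(1,0)$. Then we apply $\chi(D)$, where $\chi=1$ for $|\xi|\le\theta/2$. All space derivatives of the symbols are $O(R^{-1})$. The symbolic calculus and (Y2) therefore give
\[
(D_t+a^w)v=\chi(D)f'+g',\quad \|f'\|_{Y'}\lesssim\|f\|_{Y'},\quad\|g'\|\lesssim\|g\|+R^{-1}\|v\| .
\]
Also $v=\chi(D)v$.

Let $I$ be an interval as in Theorem \ref{disp} with $|I|\approx\ell'$, and let $\mathcal Tv_0=\chi(D)S(t,t_0)v_0$. By that theorem $\mathcal T:L^2\to Y$ and $\mathcal T^*:Y'\to L^2$ are bounded on $I$. The part $t'<t$ of $\mathcal T\mathcal T^*$ is bounded from $Y'$ to $Y$ by the following argument of Christ and Kiselev \cite{CK}. Given $[w]\le1$, bisect $I$ repeatedly so that each interval $J$ of generation $j$ carries the fraction $2^{-j}$ of $\int_{I\times\R^d}w^q$. Almost everywhere on $\{w>0\}$, the retarded operator is the sum of $1_J\mathcal T\mathcal T^*1_{J'}$ over all pairs of siblings with $J'$ to the left of $J$. We have $[1_Jw]\le2^{-j\e/q}$. So by (Y3) generation $j$ has norm $O(2^{-j\e/2q})$ from $Y'$ to $L^2(w)$, and these norms are summable.

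Now choose $t_0$ in the left half of $I$ with $\|v(t_0)\|^2\lesssim|I|^{-1}\|1_Iv\|^2$. Duhamel's formula gives \eqref{sa} with the left side restricted to the right half of $I$ and the right side restricted to $I$. Summation with (Y3) proves \eqref{sa}.

{\bf (ii) A square function bound.} Let $m_j$, $j\in\Z$, be a smooth dyadic partition of unity in $\ell k\cdot D$. Here $m_0$ is supported where $|\ell k\cdot\xi|\le2$, and $m_{\pm j}$, $j\ge1$, where $\pm\ell k\cdot\xi\in[2^{j-1},2^{j+1}]$. Then $m_j$ is a convolution along $k$ on the scale $2^{-|j|}|k|\ell$, and $|k|\ell\le R^{1/2}$. So the $m_j$ are uniformly bounded on $Y$, and
\begin{equation}\label{comm}
\|[U,m_j]\|_{L^2\to L^2}\lesssim2^{-|j|}|k|\ell R^{-1}\le2^{-|j|}\ell^{-1}.
\end{equation}
We claim that
\begin{equation}\label{lp}
\Big\|\sum m_jv_j\Big\|_Y^2\lesssim\sum\|m_jv_j\|_Y^2,\qquad\sum\|m_jf\|_{Y'}^2\lesssim\|f\|_{Y'}^2 .
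\end{equation}

Partition $\R^n$ into cubes $c$ of side $R^{1/2}$. Let $[w]\le1$ and $\omega_c=\|w\|_{L^q(c)}$. Up to a constant factor $[w]$ depends only on the numbers $\omega_c$. Hence $\sum\omega_c\|v\|_{L^p(c)}^2\lesssim\|v\|_Y^2$. Let $\psi_c$ be Schwartz functions adapted to $c$, with $|\psi_c|\ge1$ on $c$ and spectrum in $B(0,R^{-1/2}/4)$. By (Y2) also $\sum\omega_c\|\psi_cv\|_{L^p}^2\lesssim\|v\|_Y^2$. Multiplication by $\psi_c$ moves $\ell k\cdot\xi$ by at most $1/4$. So the Littlewood--Paley inequality in $L^p$ gives
\[
\int w\Big|\sum_jm_jv_j\Big|^2\lesssim\sum_c\sum_j\omega_c\|\psi_cm_jv_j\|_{L^p}^2\lesssim\sum_j\|m_jv_j\|_Y^2 .
\]
The second bound in \eqref{lp} is dual to the first.

{\bf (iii) The skewadjoint part.} We use the dyadic decomposition as in Kenig, Ruiz and Sogge \cite{KRS}. Let $\Pi$ be a smooth frequency cutoff to $B(0,10)$ which equals one on $B(0,5)$. By the definition of $Z$,
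\[
\|\Pi f\|_{Y'}+\|f\|_{H^{-1}}\lesssim\|f\|_{Z'} .
\]
Ellipticity gives $\|(1-\Pi)v\|_{H^1}\lesssim\|f+g\|_{H^{-1}}+R^{-1}\|v\|$, which suffices for the high frequencies.

Let $v_j=m_j\Pi v$, $f_j=m_j\Pi f$ and $\ell_j=2^{-|j|}\ell$. If $v_j\ne0$, then $\ell_j\gtrsim1$. By \eqref{comm},
\[
P_kv_j=f_j+g_j,\qquad\sum\|g_j\|^2\lesssim\|g\|_{H^{-1}}^2+\ell^{-2}\|v\|^2 .
\]
Since $\|k\cdot\nabla v_j\|\lesssim\ell_j^{-1}\|v_j\|$, \eqref{sa} gives
\[
\|v_j\|_Y\lesssim\ell_j^{-1/2}\|v_j\|+\ell_j^{1/2}\|g_j\|+\|f_j\|_{Y'} .
\]
For $j\ne0$ the imaginary part of $\la P_kv_j,v_j\ra$ yields
\[
\ell_j^{-1}\|v_j\|^2\lesssim\|g_j\|\|v_j\|+\|f_j\|_{Y'}\|v_j\|_Y .
\]
The last two bounds imply $\|v_j\|_Y\lesssim\ell^{1/2}\|g_j\|+\|f_j\|_{Y'}$ for $j\ne0$. We sum the squares using \eqref{lp}, and part A follows.
\end{proof}

\section{The Carleman inequality with a short range potential}\label{glue}

We now prove Proposition \ref{carleman}. The notation is again that of Section \ref{carl}.

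{\bf (i) Localization.} Fix small constants $c\ll c'\ll1$, depending on $V$. Since $|\nabla\ell|\lesssim1$, we can cover $\{r\ge R_0\}$ by balls $B_j=B(x_j,\ell_j)$, $\ell_j=c\,\ell(x_j)$, with bounded overlap. We choose them together with real $\zeta_j\in C_0^\infty(B_j)$ such that $\sum\zeta_j^2=1$ for $r\ge R_0$ and $|\nabla^s\zeta_j|\lesssim\ell_j^{-s}$. Put
\begin{gather*}
r_j=|x_j|,\quad k_j=\beta(r_j)\frac{x_j}{r_j^2},\quad \Lambda_j=\sqrt{V(x_j)+|k_j|^2},\quad\rho_j=\sqrt{\Lambda_j/\ell_j},\\
e_j(x)=(\Lambda_j\ell_j)^{1/2}e^{h(r_j)+k_j\cdot(x-x_j)} .
\end{gather*}
Because $|\nabla^2h|\lesssim\ell^{-2}$, on $B_j$ we have
\begin{equation}\label{wt}
\Lambda\approx\Lambda_j,\qquad e^h\Lambda\approx\rho_je_j,\qquad e^h\ell\approx\rho_j^{-1}e_j .
\end{equation}
Also $\Lambda_j\ell_j\gtrsim r_j^{1/2}$, and hence
\begin{equation}\label{cut}
|e_j[\Delta,\zeta_j]e_j^{-1}v|\lesssim\rho_j^2\big(|v|+\Lambda_j^{-1}|\nabla v|\big).
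\end{equation}

Using a smooth cutoff, let $V_j$ equal $V$ on $B(x_j,c'r_j)$ and $V(x_j)$ outside the double of this ball. Let $L_j=e_j(\Delta+V_j)e_j^{-1}$. The rescaling $\tilde v(y)=\Lambda_j^{1-n/2}v(y/\Lambda_j)$ turns $\Lambda_j^{-2}L_j$ into an operator $P_k$. It satisfies \eqref{par} with
\[
(R,\ell,k)=(\Lambda_jr_j,\ \Lambda_j\ell_j,\ k_j/\Lambda_j).
\]
Set $\|v\|_{Z_j}=\|\tilde v\|_Z$. Part A of Proposition \ref{local} gives
\begin{equation}\label{LA}
\|v\|_{Z_j}\lesssim\rho_j\|v\|+\rho_j^{-1}\|g\|+\|f\|_{Z_j'}\qquad\text{if }L_jv=f+g .
\end{equation}
Part B provides for each $f$ a solution of $L_j\psi=f+g$ with
\begin{equation}\label{LB}
\rho_j\big(\|\psi\|+\Lambda_j^{-1}\|\nabla\psi\|\big)+\rho_j^{-1}\|g\|\lesssim\|f\|_{Z_j'} .
\end{equation}

{\bf (ii) The potential.} We claim that for large $R_0$
\begin{equation}\label{LW}
\|W_1v\|_{Z_j'}\lesssim\delta\|v\|_{Z_j}\qquad\text{if }\supp v\subset B_j .
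\end{equation}
Let $w$ be the restriction of $W_1^*$ to $B(x_j,\ell_j+1)$. By \eqref{form} it suffices to show that $\int wn_v^2\lesssim\delta\|v\|_{Z_j}^2$ for all $v\in H^1$. The $H^1$ component in the definition of $Z$ is handled by \eqref{sup}. So let $v$ have spectrum in $B(0,10\Lambda_j)$. We must prove
\begin{equation}\label{low}
\int wn_v^2\lesssim\delta\|\tilde v\|_Y^2 .
\end{equation}
Put $R=2r_j/3$, so that $B(x_j,c'r_j)\subset A_R$.

If $|k_j|\ge1$, then $\ell_j\le r_j^{1/2}$. Hence $\|w\|_{L^q}\lesssim\ft_R(W_1)\le\delta$. Moreover
\[
\|n_v\|_{L^p}\lesssim\|v\|_{W^{\sigma,p}}\lesssim\Lambda_j^{\frac1{n+1}}\|v\|_{L^p}=\|\tilde v\|_{L^p}\le\|\tilde v\|_Y ,
\]
and \eqref{low} follows.

If $|k_j|\le1$, then $\Lambda_j\approx1$ and $n_v\lesssim\la\cdot\ra^{-A}*|v|$. Also $\|w\|_{L^q}\le\fa_R(W_1)$. By (Y2) and A2, \eqref{low} follows once we show
\begin{equation}\label{cover}
\|\la R^{-1/2}\dist(\cdot,\gamma)\ra^{-m}w\|_{L^q}\lesssim\ft_R(W_1)
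\end{equation}
for each arc $\gamma$ of a ray of $V_j+|k_j|^2$ of length at most $\ell_j$. Since $m=3n$, it is enough to cover the part of $\supp w$ within distance $LR^{1/2}$ of $\gamma$ by $O(L^{2n})$ $R$-tubes, for each $L\ge1$.

For $L\ge cR^{1/2}$ we cover $\supp w$ by balls of radius $R^{1/2}$. For smaller $L$ we may assume $\gamma\subset B(x_j,Ccr_j)$, where $V_j=V$. Replacing $V+|k_j|^2$ by $V$ changes the right side of \eqref{ray} by $O(|k_j|^2/R)$. This moves $\gamma$ by $O(|k_j|^2\ell_j^2/R)=O(1)$, so we may assume that $\gamma$ is a ray of $V$. The flow of \eqref{ray} is bi-Lipschitz for the metric $|d\gamma|+R|d\dot\gamma|$. Hence each point within distance $LR^{1/2}$ of $\gamma$ lies on an arc whose initial data are within $CLR^{1/2}$ of those of $\gamma$. A net of mesh $R^{1/2}/C$ in this set of data gives the required tubes. This proves \eqref{cover}, and so \eqref{LW}.

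{\bf (iii) Summation.} Let $u$ be as in Proposition \ref{carleman}, with $F=(\Delta+V+W)u\in L^2$. Set
\[
G=F-W_2u,\qquad v_j=e_j\zeta_ju,\qquad f_j=-W_1v_j,\qquad \mathcal M^2=\sum\|v_j\|_{Z_j}^2 .
\]
The sum is finite. Let $\psi_j$ be given by \eqref{LB} for $f_j$, and let $u_1=\sum\zeta_je_j^{-1}\psi_j$. Since $\sum\zeta_je_j^{-1}f_j=-W_1u$, the bounds \eqref{wt}, \eqref{cut}, \eqref{LB} and \eqref{LW} give
\[
(\Delta+V)u_1=-W_1u+G_1,\qquad\mathcal N(u_1)+\|e^h\ell G_1\|\lesssim\delta\mathcal M .
\]
Thus $(\Delta+V)(u-u_1)=G-G_1$, and Proposition \ref{l2} yields
\[
\mathcal N(u)\lesssim\|e^h\ell G\|+\delta\mathcal M .
\]
Next, $L_jv_j=f_j+e_j(\zeta_jG+[\Delta,\zeta_j]u)$. By \eqref{LA},
\[
\mathcal M\lesssim\mathcal N(u)+\|e^h\ell G\|+\delta\mathcal M .
\]
Finally $\ell|W_2|\le\delta$ for $r\ge R_0$, so $\|e^h\ell G\|\le\|e^h\ell F\|+\delta\mathcal N(u)$. For small $\delta$ these three bounds imply \eqref{ce}. \qed

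\section{Counterexamples}\label{examples}

The proof of Theorem \ref{counter} uses the revivals of periodic Schr\"odinger waves at rational times. The same mechanism is behind Bourgain's observation \cite{B} that the critical Strichartz estimate on the torus must have a loss. Let $\mathcal S=\partial_s-\frac i{2\pi}\Delta_y$ on $\mathbb T^n=\R^{1+d}/\Z^{1+d}$.

\begin{lemma}\label{torus}
For each $\delta>0$ there are smooth functions $v,\tilde v$ and $\lambda\ge0$ on $\mathbb T^n$ such that $v\ne0$ almost everywhere and
\[
\mathcal Sv=0,\qquad|v+\mathcal S\tilde v|\le\lambda|v|,\qquad\|\lambda\|_{L^q}\le\delta .
\]
\end{lemma}

\begin{proof}
Let $B$ be the unit ball of $\R^{1+d}$. For $g\in C_0^\infty(B)$ set
\[
\Phi(s)=\int_\R e^{i(s-s')\Delta/2\pi}g(s')\,ds' .
\]
By Holmgren's theorem a free wave in $H^{-d}(\R^d)$ which vanishes on $B$ is zero. So the functions $\Phi(0)$ are dense in $H^d$. Approximating a Gaussian wave, we can fix $g$ with $|\Phi|\ge2$ on $B$. The function $\Phi(s)$ is Schwartz, uniformly for $|s|\le1$. For large $N$ let
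\[
v(s,y)=\sum_{b\in\Z^d}\Phi(N^2s,N(y-b)).
\]
This is a nonzero solution of $\mathcal Sv=0$ on $\mathbb T^n$. Its spectrum in $s$ is one-sided, and its Fourier coefficients in $s$ are trigonometric polynomials in $y$. By the theorem of F.\ and M.\ Riesz, $v\ne0$ almost everywhere.

Let $P$ be an odd prime and $1\le a<P$. On periodic functions, $e^{i(a/P)\Delta/2\pi}$ is a linear combination of the translations by $b/P$, $b\in(\Z/P\Z)^d$. The coefficients $\gamma_b$ are Gauss sums of modulus $P^{-d/2}$. Thus
\[
v(\tfrac aP+s,y)=\sum_{b\in\Z^d}\gamma_b\,\Phi\big(N^2s,N(y-\tfrac bP)\big).
\]
Define $G_{a,P}$ on $\mathbb T^n$ by the same formula for $|s|\le\frac12$, with $N^2g$ in place of $\Phi$. Then $\int_0^1e^{-is\Delta/2\pi}G_{a,P}(s)\,ds=v(0)$. So $G_{a,P}$ and $v$ have the same Fourier coefficients on the characteristic set of $\mathcal S$.

Take a finite set of odd primes and put
\[
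\Xi=\sum_P(P-1)P^{-2},\qquad G=\Xi^{-1}\sum_{a,P}P^{-2}G_{a,P}.
\]
The symbol of $\mathcal S$ takes values in $2\pi i\Z$, so $G-v=\mathcal S\tilde v$ for a smooth $\tilde v$. If $N$ is large enough, the supports of the $G_{a,P}$ are disjoint and have measure $O(P^dN^{-d-2})$. On them $|v|\ge P^{-d/2}$ and $|G_{a,P}|\lesssim N^2|v|$. Since $2q=d+2$,
\[
\|G/v\|_{L^q}^q\lesssim\Xi^{-q}\sum_P(P-1)P^{d-2q}=\Xi^{1-q}.
\]
The sum $\Xi$ can be made arbitrarily large. Let $\lambda$ be a smooth majorant of $|G/v|$ which is uniformly close to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
{\bf (i) Blocks.} For each $j\ge1$ take $v,\tilde v,\lambda$ from Lemma \ref{torus} with $\delta=1/j$. Choose $\kappa>0$ so small that
\[
\kappa\|v+\mathcal S\tilde v\|_{L^\infty}\le\frac1j,\qquad\|\lambda_1\|_{L^q}\le\frac2j,\quad\text{where }\lambda_1=\lambda+\frac\kappa{\kappa+|v|}.
\]
For a large $H\ge1$ choose nonnegative $\chi,\tilde\chi,\mu\in C_0^\infty((0,H))$ with $\chi,\tilde\chi\le1$ and
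\[
\int\chi\ge\frac H2,\quad\mu=\frac1\kappa\text{ on }\supp\chi,\quad|\mu'|\le\mu+\kappa,\quad\tilde\chi=1\text{ on }\supp\mu .
\]
We write $C_j$ for constants which depend on these data. Implicit constants depend only on $n$.

A block of type $j$ is an annulus $r_0\le r\le e^Hr_0$. On it we evaluate $\chi,\tilde\chi,\mu$ at $\ln(r/r_0)$. With $x=(x_1,x')$, we evaluate the periodic functions at
\begin{equation}\label{sy}
s=\pi r_0^{-2/3}x_1+r_0^{-11/6}|x'|^2,\qquad y=r_0^{-1/3}x' .
\end{equation}
The quadratic term prevents a tube from staying near one revival time. We fill the exterior of a large ball with consecutive blocks. Their types start at one and increase to infinity in steps of at most one, so slowly that $r_0$ is as large in terms of $j$ as is needed below.

{\bf (ii) An approximate solution.} Let $b(r)$ equal one in the inner ball and satisfy $rb'=-2n\chi b$ on the blocks. Across a block it decreases at least by the factor $e^{-nH}$. Set $\mu=0$ in the inner ball and define
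\begin{gather*}
u_0=\Re\Big(e^{ix_1}\big(\mu b\,v+\pi^{-1}r_0^{2/3}\partial_1(\mu b)\,\tilde v\big)\Big)+b\cos x_2,\\
E=\mu b|v|+b .
\end{gather*}
Then $u_0$ is smooth and $|u_0|\lesssim E\le r^{-n+o(1)}$. For $G=v,\tilde v$ we have $|\nabla_xG|\le C_jr_0^{-1/3}$ and
\[
(2i\partial_1+\Delta_x)G=2\pi i\,r_0^{-2/3}\mathcal SG+O(C_jr_0^{-7/6}).
\]
Therefore $f=(\Delta+1)u_0$ satisfies
\[
|f|\le2|\partial_1(\mu b)|\,|v+\mathcal S\tilde v|+2|\nabla b|+C_jr_0^{-7/6}b .
\]
Here $|\partial_1(\mu b)|\lesssim r^{-1}(\mu+\kappa)b$ and $|\nabla b|\lesssim r^{-1}\chi b$. On $\supp\chi$ we have $b=E\kappa/(\kappa+|v|)$. Hence
\[
|f|\lesssim wE,\qquad w=r^{-1}\big(j^{-1}+\tilde\chi\lambda_1\big).
\]
In the inner ball $f=0$, and we extend $w$ continuously by a constant. The function $w$ is uniformly as small as we wish, and tends to zero at infinity. The gradients of $\ln w$ and $\ln E$ are $O(C_jr_0^{-1/3})$, except that $w$ jumps by a factor at most two where the type changes. So both $w$ and $wE$ change at most by a factor $Ce^{\rho/2}$ over a distance $\rho$.

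{\bf (iii) Correction.} On each unit cube, $u_0/E$ is uniformly as close as we wish to a function
\[
\omega\cos(x_1+\theta_1)+(1-\omega)\cos(x_2+\theta_2),\qquad0\le\omega\le1 .
\]
These functions form a compact, translation invariant family of nonzero analytic functions. Hence for each small $\rho_0$ there is $c>0$ such that $\Omega=\{|u_0|\ge cE\}$ fills at least half of every cube of side $\rho_0$. By Poincar\'e's inequality on these cubes we can fix $\rho_0$ and $K$, depending only on $n$, so that
\[
\mathcal L=-\Delta-1+K1_\Omega\ge3 .
\]
Let $\psi=\mathcal L^{-1}f$. Testing with $e^{-2|\cdot-x|}\psi$ gives
\[
\|e^{-|\cdot-x|}\psi\|\le\|e^{-|\cdot-x|}f\|\lesssim w(x)E(x).
\]
By interior estimates $|\psi|\lesssim wE$. So $u=u_0+\psi\in L^2$ is real, $|u|\ge cE/2$ on $\Omega$, and $(\Delta+1)u=K1_\Omega\psi$. Set $W=-K\psi/u$ on $\Omega$ and $W=0$ elsewhere. Then $u\in H^2$ solves \eqref{eq} with $V=1$, and $|W|+W^*\lesssim w$.

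{\bf (iv) The norm on tubes.} An $R$-tube lies in a cylinder $T$ of radius $R^{1/2}$ and length $2R$, and $|T|\approx R^q$. The annulus $A_R$ meets at most two blocks. Fix a type $j$. We claim that the map \eqref{sy} equidistributes $T$ in $\mathbb T^n$ as $r_0\to\infty$, uniformly in $T$ and in $r_0/2\le R\le e^Hr_0$.

It suffices to consider the average of $e^{2\pi i(k_0s+k\cdot y)}$ over $T$, for fixed $(k_0,k)\ne0$. If $k\ne0$, we integrate along chords parallel to $(0,k)$. On them the derivative of the phase is monotone and $\gtrsim r_0^{-1/3}$, so the average is $O(r_0^{1/3}R^{-1/2})$. If $k=0$, we integrate along segments parallel to the axis direction $(\omega_1,\omega')$, parametrized by $[0,1]$. On them $s$ is a quadratic polynomial. Its quadratic coefficient is $\gtrsim r_0^{1/6}$ if $|\omega'|\ge\frac12$, and its linear coefficient has size $\gtrsim r_0^{1/3}$ otherwise. By van der Corput's lemma the average tends to zero.

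So for large $r_0$ the average of $\lambda_1^q$ over $T$ is $O(j^{-q})$. This gives $\ft_R(W)\lesssim1/j$, where $j\to\infty$ as $R\to\infty$.
\end{proof}

We close by showing that the bound for $\nabla^2V$ in A1 cannot be relaxed to $O(\la x\ra^{-2+c})$ for any $c>0$, even when $W\in L^q$. The example combines the ansatz of \cite{IJ,FS} with the thin waveguides of Smith and Sogge \cite{SS}. Let $\frac13<a<\frac12$, write $x=(t,y)$, and set
\[
\varrho=(1+t^2+\la y\ra^{2/a})^{1/2},\qquad F=\varrho^{-n},\qquad V=1-\frac{\Delta_yF}F .
\]
For derivatives of order at most four, $|\partial_t^j\partial_y^\gamma F|\lesssim\varrho^{-j-a|\gamma|}F$. Also $\varrho\gtrsim\la x\ra$. Hence $V\to1$, $|\nabla V|\lesssim\la x\ra^{-3a}$, $\tau_0=0$ and $|\nabla^2V|\lesssim\la x\ra^{-4a}$.

Let $g(t)=t-\frac12\sin2t$ and $u=\sin t\,F(g(t),y)\in L^2$. Then
\[
\frac{(\Delta+1)u}u=\frac{4\sin2t\,F_t+4\sin^4t\,F_{tt}+\Delta_yF}{F},
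\]
with $F$ and its derivatives evaluated at $(g(t),y)$. Since $g(t)-t$ is bounded, \eqref{eq} holds with a real $W=O(1/\varrho)$. The set $\{\varrho\le R\}$ has measure $O(R^{1+ad})$ and $1+ad<q$, so $W\in L^q$.

\section{Appendix}

The following lemma shows that the short range hypothesis of \cite{KT} implies A2, up to a constant factor in $\delta$.

\begin{lemma}
We have $\|W^*\|_{L^q}\lesssim\|W\|_X$.
\end{lemma}

\begin{proof}
Let $x_j$ run over $x+10\Z^n$. Let $\varphi_j,\tilde\varphi_j$ be the translates of $\varphi,\tilde\varphi$ to $x_j$. Choose $u_j,v_j$ of norm one in $W^{\sigma,p}$ with $\la\varphi_jWu_j,v_j\ra\ge W^*(x_j)/2$. For a finitely supported sequence $a_j\ge0$, the functions $\sum a_j\varphi_ju_j$ and $\sum a_j\tilde\varphi_jv_j$ have $W^{\sigma,p}$ norm $O(\|a\|_{l^p})$. This follows by interpolation between $L^p$ and $W^{1,p}$. Testing $W$ on them gives
\[
\sum a_j^2W^*(x_j)\lesssim\|W\|_X\|a\|_{l^p}^2 .
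\]
By duality $\sum W^*(x_j)^q\lesssim\|W\|_X^q$, and we integrate over $x\in[0,10]^n$.
\end{proof}

\end{document}
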